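\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Endpoint estimates for dispersive equations]{Endpoint variational and maximal estimates for dispersive equations in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 42B25, 42B37}
\keywords{Dispersive equation; nonelliptic Schr\"odinger equation; variation operator; maximal estimate; pointwise convergence}

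\begin{abstract}
Let $\phi$ be a real symbol of order $a>1$ with $|\nabla\phi(\xi)|\gtrsim|\xi|^{a-1}$ at infinity. For all $n\ge1$ and $r>2$ we prove the endpoint estimate
$$
\Big\|\sup_{0\le t\le1}|e^{it\phi(D)}f|+V^r_{[0,1]}\{e^{it\phi(D)}f\}\Big\|_{L^{2,\infty}(B^n(0,1))}\lesssim\|f\|_{H^{1/2}(\R^n)}
$$
and its global analogue for $H^{a/2}$. Hence $e^{it\phi(D)}f\to f$ almost everywhere for every $f\in H^{1/2}(\R^n)$, which is the endpoint of the Sj\"olin--Vega theorem. For the nonelliptic Schr\"odinger equation, convergence therefore holds on $H^s(\R^n)$ if and only if $s\ge1/2$, in every dimension and for every signature. Rogers, Vargas and Vega proved this for $n=2$ and left the endpoint open for $n\ge3$. The proof uses entropy to show that few dyadic frequencies can be large at the same point of space--time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dispersive equation
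$$
\begin{cases}
\partial_tu=i\phi(D)u,&(x,t)\in\R^n\times\R,\\
u(x,0)=f(x),&x\in\R^n,
\end{cases}
$$
has the solution
$$
u(x,t)=e^{it\phi(D)}f(x)=\frac1{(2\pi)^n}\int_{\R^n}e^{i(x\cdot\xi+t\phi(\xi))}\widehat f(\xi)\,d\xi .
$$
We call a real, measurable, locally bounded function $\phi$ a \emph{dispersive symbol of order $a$} if, for some $\rho_0>0$, it is smooth on $\{|\xi|>\rho_0\}$ and satisfies there
\begin{equation}\label{symbol}
|\partial^\gamma\phi(\xi)|\le C_\gamma|\xi|^{a-|\gamma|}\quad\text{for all }\gamma,\qquad |\nabla\phi(\xi)|\ge c|\xi|^{a-1}.
\end{equation}
No curvature is assumed. Examples are all nondegenerate quadratic forms, the Zakharov--Kuznetsov symbol $\xi_1|\xi|^2$, and every real polynomial whose top order part has no critical point except the origin. The \emph{nonelliptic Schr\"odinger equation} corresponds to
\begin{equation}\label{nonell}
\phi(\xi)=\xi_1^2+\dots+\xi_m^2-\xi_{m+1}^2-\dots-\xi_n^2,\qquad 1\le m<n.
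\end{equation}

For $1\le r<\infty$, the $r$-variation of the solution in time is
$$
V^r_{[0,1]}\{u\}(x)=\sup_{0\le t_0<\dots<t_L\le1}\Big(\sum_{i=1}^L|u(x,t_i)-u(x,t_{i-1})|^r\Big)^{1/r}.
$$
It measures how quickly $u(x,\cdot)$ settles down, and together with $|f(x)|$ it dominates the maximal function. For $\phi=-|\xi|^2$ and $n=2$, Chen and Tang \cite{CT1} found the Sobolev regularity that controls it, apart from the critical exponent itself; see \cite{CT2} for higher dimensions. Here we prove an estimate \emph{at} the critical exponent for the whole class \eqref{symbol}.

\begin{theorem}\label{main}
Let $n\ge1$, let $\phi$ be a dispersive symbol of order $a>1$, and let $2<r<\infty$. Then $u=e^{it\phi(D)}f$ satisfies
\begin{align}
\Big\|\sup_{0\le t\le1}|u|+V^r_{[0,1]}\{u\}\Big\|_{L^{2,\infty}(B^n(0,1))}&\lesssim\|f\|_{H^{1/2}(\R^n)},\label{local}\\
\Big\|\sup_{0\le t\le1}|u|+V^r_{[0,1]}\{u\}\Big\|_{L^{2,\infty}(\R^n)}&\lesssim\|f\|_{H^{a/2}(\R^n)}.\label{global}
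\end{align}
Both estimates fail for $r<2$, for every such $\phi$. For the symbols \eqref{nonell}, neither Sobolev exponent can be lowered. If moreover $n\ge3$, then $L^{2,\infty}$ cannot be replaced in \eqref{local} by $L^{p,\infty}$ with $p>2$.
\end{theorem}

For rough data, $u$ denotes the representative given by the next theorem.

\begin{theorem}\label{conv}
Let $\phi$ be a dispersive symbol of order $a>1$ and let $f\in H^{1/2}(\R^n)$. For almost every $x$, the dyadic series $\sum_je^{it\phi(D)}f_j(x)$ defined in Section~\ref{prelim} converges absolutely, uniformly for $t\in[0,1]$. Its sum is continuous in $t$, and
\begin{equation}\label{ae}
\lim_{t\to0^+}e^{it\phi(D)}f(x)=f(x)\quad\text{for almost every }x\in\R^n.
\end{equation}
For the symbols \eqref{nonell}, property \eqref{ae} holds for all $f\in H^s(\R^n)$ if and only if $s\ge1/2$.
\end{theorem}

\begin{remark}
The hypothesis $a>1$ is needed. For $\phi(\xi)=\xi_1$ the solution is $f(x+te_1)$, and a function in $H^{1/2}$ can be unbounded along a hyperplane. We do not decide the case $r=2$, nor whether $L^{2,\infty}$ can be replaced by $L^2$. For the elliptic symbol $-|\xi|^2$, smaller Sobolev exponents are known, and our theorems do not improve on them.
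\end{remark}

\begin{remark}
For a single dyadic frequency, \eqref{local} follows from local smoothing. The triangle inequality then gives the Besov space $B^{1/2}_{2,1}$, so the whole difficulty is to sum over frequencies in $\ell^2$. In the elliptic endpoint theorem \cite{O1}, this summation rests on a frequency-localized estimate with an exponent $p>2$. For \eqref{nonell} with $n\ge3$, Section~\ref{counter} shows that no such estimate exists.
\end{remark}

Carleson \cite{C} asked for which $s$ the limit \eqref{ae} holds on $H^s(\R^n)$ when $\phi=-|\xi|^2$. On the line the answer is $s\ge1/4$ \cite{C,DK}. In higher dimensions, Bourgain \cite{B} showed that $s\ge\frac n{2(n+1)}$ is necessary. Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} proved convergence above this exponent, and the case of equality was recently obtained in \cite{O1,O2}.

The condition $s>1/2$ was found earlier by Sj\"olin \cite{S} and Vega \cite{V}. It comes from local smoothing and persists for general dispersive symbols; see \cite{BD,CS,KPV}. The global condition $s>a/2$ goes back to Cowling \cite{Co} and Carbery \cite{Cb}. Rogers, Vargas and Vega showed that $1/2$ is the true threshold once ellipticity is dropped; see \cite{Chu} for related counterexamples.

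\begin{theoremA}[\cite{RVV}]\label{thA}
Let $\phi$ be given by \eqref{nonell}. Then \eqref{ae} holds for all $f\in H^s(\R^n)$ if $s>1/2$, and fails for some $f\in H^s(\R^n)$ if $s<1/2$. If $n=2$, it also holds for $s=1/2$.
\end{theoremA}

To our knowledge, the case $s=1/2$ had remained open for every $n\ge3$. Theorem~\ref{conv} settles it. Together with the elliptic results above, this answers Carleson's question, endpoint included, for all nondegenerate quadratic symbols.

Variational inequalities originate in the work of L\'epingle \cite{L} on martingales and of Bourgain \cite{B89} in ergodic theory. They are usually proved by comparison with a square function and a martingale; see \cite{JSW}. We also use a square function, but the interaction of different frequencies is controlled by geometry.

We now outline the proof.
\begin{enumerate}
\item Let $u_j$ be the part of $u$ at frequency $2^j$. The key estimate, Proposition~\ref{key}, says that the $J$-th largest of the numbers $|u_j(x,t)|$ decays like $e^{-c\sqrt J}$, even after taking the supremum in $t$. To prove it, we suppose that many $u_j$ are large at each point of a graph $t=t(x)$.
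\item Since $a>1$, a wave of high frequency travels almost instantaneously on the time scale of a much lower frequency. Its energy is therefore nearly invariant under spatial translation in its direction of motion. An entropy inequality transfers this invariance to the measure on the graph, at all but a few scales.
\item If that measure is invariant along a subspace $\Lambda$, then a wave moving parallel to $\Lambda$ cannot stay large on the graph. Thus one of the lower frequencies supplies a direction outside $\Lambda$. This can happen only $n$ times.
\item Proposition~\ref{key} and the square function give the variational estimate.
\end{enumerate}
Entropy increments across scales are familiar from Hochman--Shmerkin \cite{HS}, and they appear in \cite{O1} for a different purpose. Step (2) is modeled on the principle that a measure spread along curves in several directions is infinitesimally invariant along their span; see Alberti--Marchese \cite{AM}. We use no theorem from these works. Apart from standard Fourier analysis, the only external input to Theorem~\ref{main} is Yomdin's bound on near-critical values of polynomials.

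\medskip\noindent\textit{Organization.} Section~\ref{prelim} collects the standard tools. Section~\ref{keysec} proves the key estimate. Section~\ref{suff} deduces the positive assertions of both theorems, and Section~\ref{counter} gives the counterexamples.

\medskip\noindent\textit{Notation.}
\begin{enumerate}
\item $A\lesssim B$ means $A\le CB$, with $C$ depending only on $n$, $\phi$ and $r$. We write $A\approx B$ if also $B\lesssim A$.
\item $|E|$ is Lebesgue measure and $\|\nu\|$ is the total mass of a positive measure $\nu$.
\item $\|G\|_{L^{p,\infty}(\Omega)}=\sup_{\lambda>0}\lambda|\{x\in\Omega:|G(x)|>\lambda\}|^{1/p}$. For $p=2$ this is equivalent to a norm.
\item Points of $\R^{n+1}$ are denoted by $y,z$. A vector $h\in\R^n$ is identified with $(h,0)$. The spectrum of a function is the support of its Fourier transform.
\end{enumerate}

\section{Preliminaries}\label{prelim}

We treat \eqref{local} and \eqref{global} together. Let $(\Omega,s,w)$ be one of the triples
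$$
\big(B^n(0,1),\ \tfrac12,\ (1+|x|)^{-2}\big),\qquad\big(\R^n,\ \tfrac a2,\ (1+|t|)^{-2}\big).
$$
In both cases $w\ge1/4$ on $\Omega\times[0,1]$. Fix $j_0\ge1$ with $2^{j_0}\ge4\rho_0$, and write $f=\sum_{j\ge0}f_j$, where
$$
\widehat f_0=1_{\{|\xi|<2^{j_0}\}}\widehat f,\qquad f_j=0\quad(0<j<j_0),\qquad\widehat f_j=1_{\{2^j\le|\xi|<2^{j+1}\}}\widehat f\quad(j\ge j_0).
$$
Put $u_j=e^{it\phi(D)}f_j$; these functions are bounded and continuous. Until the end of Section~\ref{keysec} we assume that $\widehat f$ has compact support, so only finitely many $u_j$ are nonzero.

\begin{lemma}\label{smooth}
If $j\ge j_0$ and $g$ has spectrum in $\{2^j\le|\xi|\le2^{j+1}\}$, then
\begin{equation}\label{ls}
2^{aj}\int_{\R^{n+1}}w\,|e^{it\phi(D)}g|^2\,dx\,dt\lesssim2^{2sj}\|g\|_2^2.
\end{equation}
Moreover, the square function
$$
S=\Big(\sum_{j\ge0}\Big[\sup_{0\le t\le1}|u_j|^2+\big(V^2_{[0,1]}\{u_j\}\big)^2\Big]\Big)^{1/2}
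$$
satisfies $\|S\|_{L^2(\Omega)}\lesssim\|f\|_{H^s}$.
\end{lemma}

\begin{proof}
For the second triple, \eqref{ls} is Plancherel's theorem. For the first, cover the annulus by $O(1)$ cubes on each of which $|\partial_l\phi|\gtrsim2^{(a-1)j}$ for some $l$. On such a cube, replace $\xi_l$ by the variable $\phi(\xi)$ and apply Plancherel's theorem with $x_l$ fixed. The integral of $|e^{it\phi(D)}g|^2$ in the other variables is then $O(2^{(1-a)j}\|g\|_2^2)$. Now use $w\le(1+|x_l|)^{-2}$.

Let $G\in C^1([0,1])$, $\lambda\ge1$ and $I=[t,t']\subset[0,1]$. If $|I|<1/\lambda$, then $|G(t')-G(t)|^2\le\lambda^{-1}\int_I|G'|^2$. Otherwise $\sup_I|G|^2\le\lambda\int_I|G|^2+2\int_I|GG'|$. Hence
$$
\sup_{[0,1]}|G|^2+\big(V^2_{[0,1]}\{G\}\big)^2\lesssim\int_0^1\big(\lambda|G|^2+\lambda^{-1}|G'|^2\big)\,dt .
$$
Take $G=u_j(x,\cdot)$ and $\lambda=2^{aj}$, integrate over $\Omega$, and apply \eqref{ls} to $f_j$ and $2^{-aj}\phi(D)f_j$. For $j=0$ use Plancherel's theorem instead.
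\end{proof}

For $z=(x,t)$ put $\|z\|_j=2^j|x|+2^{aj}|t|$. A function $\Psi\ge0$ is \emph{$j$-tempered} if
$$
\Psi(y+z)\le C(1+\|z\|_j)^C\,\Psi(y)\qquad(y,z\in\R^{n+1}),
$$
with $C$ depending only on $n$ and $a$. Products and quotients of positive $j$-tempered functions are $j$-tempered, and so are their convolutions with positive measures. A $j$-tempered function is $j'$-tempered for all $j'\ge j$. The weight $w$ is $0$-tempered.

Let $W_j(z)=2^{(n+a)j}(1+\|z\|_j)^{-D}$, where $D$ is a large constant.

\begin{lemma}\label{weights}
\textup{(i)} Let $G$ be bounded, with spectrum in $\{|\xi|\lesssim2^j,\ |\tau|\lesssim2^{aj}\}$. Then $|G(z)|^2\lesssim(|G|^2*W_j)(y)$ whenever $\|y-z\|_j\le1$. If $\Psi$ is $j$-tempered and $t(x)$ is measurable, then
$$
\int(\Psi|G|^2)(x,t(x))\,dx\lesssim2^{aj}\int\Psi|G|^2\,dx\,dt .
$$
\textup{(ii)} Let $\Psi:\R^n\to[0,\infty)$ be bounded and satisfy $\Psi(x+h)\le C(1+N|h|)^C\Psi(x)$. If $|\partial^\gamma m|\le C_\gamma N^{-|\gamma|}$ for all $\gamma$, then $m(D)$ is bounded on $L^2(\Psi)$, uniformly in $N$.

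\noindent\textup{(iii)} If $\Psi$ is as in \textup{(ii)} and the functions $g_\theta\in L^2$ have spectra in distinct cubes of a grid of side $N$, then $\int\Psi|\sum_\theta g_\theta|^2\lesssim\sum_\theta\int\Psi|g_\theta|^2$.
\end{lemma}

\begin{proof}
(i) Write $G$ as its convolution with a Schwartz kernel adapted to $\|\cdot\|_j$ and apply Cauchy--Schwarz. For the second assertion, move $\Psi$ inside the convolution at the cost of lowering $D$, and use $\int W_j((x,t(x))-y)\,dx\lesssim2^{aj}$.

For (ii) and (iii), rescale to $N=1$ and tile $\R^n$ by unit cubes $Q$ with centers $x_Q$. Multiplication by $m$ is bounded on every $H^D$, so $\|1_{Q'}m(D)1_Q\|_{L^2\to L^2}\lesssim_D(1+|x_Q-x_{Q'}|)^{-D}$. Schur's test gives (ii). For (iii), take translates $\psi_Q$ of a Schwartz function with spectrum in the unit ball, such that $|\psi_Q|\ge1$ on $Q$. The spectra of the $\psi_Qg_\theta$ have bounded overlap, so $\int_Q|\sum g_\theta|^2\lesssim\sum_\theta\|\psi_Qg_\theta\|_2^2$. Multiply by $\Psi(x_Q)$ and use $\sum_Q\Psi(x_Q)|\psi_Q|^2\lesssim\Psi$.
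\end{proof}

\begin{lemma}[Yomdin \cite{Y}; see also \cite{YC}]\label{yomdin}
Let $P$ be a real polynomial of degree at most $m$ on $\R^d$, and let $\eta>0$. The set $\{P(\zeta):\zeta\in[0,1]^d,\ |\nabla P(\zeta)|\le\eta\}$ can be covered by $C(d,m)$ intervals of length $\eta$.
\end{lemma}

\begin{lemma}\label{sard}
Let $g$ be real-valued on $[-3,3]^d$, with derivatives of order at most $2d+1$ bounded by $O(1)$, and let $0<\eta<1$. The $\eta$-neighborhood of $\{g(\zeta):|\nabla g(\zeta)|\le\eta\}$ has measure $O(\eta^{1/2})$.
\end{lemma}

\begin{proof}
The case $d=0$ is trivial. Otherwise cover the domain by $O(\eta^{-1/2})$ cubes of side $\eta^{1/(2d)}$. On each cube, $g$ is within $O(\eta)$ of its Taylor polynomial of degree $2d$ in the $C^1$ norm. By Lemma~\ref{yomdin}, each cube contributes $O(1)$ intervals of length $O(\eta)$.
\end{proof}

\section{Estimates for simultaneously large frequencies}\label{keysec}

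For $J\ge1$ define
$$
b_J(x)=\sup_{0\le t\le1}\big(\text{the $J$-th largest of the numbers }|u_j(x,t)|,\ j\ge0\big).
$$

\begin{proposition}\label{key}
There is $c>0$ such that $\|b_J\|_{L^{2,\infty}(\Omega)}\lesssim e^{-c\sqrt J}\|f\|_{H^s}$ for all $J\ge1$.
\end{proposition}

Let $K\ge K_0$ be a power of $2$, where $K_0$ is large in terms of $n$ and $\phi$. \emph{Implicit constants never depend on $K$.} Put
$$
R=K^{n+1}=2^\kappa,\qquad\ell=\big\lceil\kappa/\min\{1,a-1\}\big\rceil .
$$
Thus $j_0\le\kappa\le\ell\lesssim\kappa$.

For $j\ge\kappa$, let $\Theta_j$ be the family of dyadic cubes of side $2^j/R$ that meet $\{2^j\le|\xi|<2^{j+1}\}$. Then $\#\Theta_j\le(6R)^n$. For $\theta\in\Theta_j$ let $u_\theta$ be the solution whose datum has Fourier transform $1_\theta\widehat f_j$, so that $u_j=\sum_{\theta\in\Theta_j}u_\theta$.

Fix a $1/R$-net $\mathcal N$ in the unit sphere with $\#\mathcal N\le R^n/2$. For a cube $\theta$ with center $\xi_\theta$, choose $v_\theta\in\mathcal N$ within $1/R$ of $-\nabla\phi(\xi_\theta)/|\nabla\phi(\xi_\theta)|$. Define measures on $\R^{n+1}$ by
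$$
d\nu_\theta=2^{aj}w|u_\theta|^2\,dx\,dt\quad(\theta\in\Theta_j),\qquad\nu_j=\sum_{\theta\in\Theta_j}\nu_\theta .
$$
By \eqref{ls},
\begin{equation}\label{mass}
\sum_{j\ge\kappa}\|\nu_j\|\lesssim\|f\|_{H^s}^2 .
\end{equation}

Finally, let $\Pi_j(x,t)$ be the product of the Poisson kernel of width $2^{-j}$ in $x$ and the Poisson kernel of width $2^{-aj}$ in $t$. It is even and $j$-tempered, and its integral is $1$. The semigroup property gives
\begin{equation}\label{semigroup}
\Pi_{j-\kappa}=\Pi_j*\Gamma_j\qquad(j\ge\kappa),
\end{equation}
where $\Gamma_j$ is again a product of Poisson kernels and $\Gamma_j\approx\Pi_{j-\kappa}$.

\subsection{An entropy inequality}
The first lemma says that the density of one measure with respect to another is locally constant at most scales. The ratio of their masses enters only through its logarithm.

\begin{lemma}\label{entropy}
Let $(\alpha^j)_{j\ge0}$ and $(\beta^j)_{j\ge0}$ be nonincreasing sequences of positive measures on $\R^{n+1}$, with $\|\alpha^0\|\le\mathfrak a$, $\|\beta^0\|\le\mathfrak b$ and $0<\mathfrak a\le\mathfrak b<\infty$. Suppose that
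$$
A_j:=\alpha^j*\Pi_j\le\beta^j*\Pi_j=:B_j\qquad(j\ge0).
$$
For $j\ge\kappa$ put $q_j=(\alpha^j*\Pi_{j-\kappa})/(\beta^j*\Pi_{j-\kappa})$, with $q_j=0$ if $\alpha^j=0$. Then $q_j$ is $(j-\kappa)$-tempered, and there are functions $\cE_j\ge0$ such that
\begin{equation}\label{twosided}
A_j\lesssim q_jB_j+\cE_j,\qquad q_jB_j\lesssim A_j+\cE_j,\qquad\sum_{j\ge\kappa}\int\cE_j\le\kappa\,\mathfrak a\Big(1+\log\frac{\mathfrak b}{\mathfrak a}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For integrable functions $0\le A\le B$, let
$$
\cH(A,B)=\int A\Big(1+\log\frac BA\Big).
$$
In this range the integrand lies between $0$ and $B$ and is nondecreasing in both $A$ and $B$. Put $\cH_j=\cH(A_j,B_j)$. Jensen's inequality gives $0\le\cH_j\le\mathfrak a(1+\log(\mathfrak b/\mathfrak a))$.

Fix $j\ge\kappa$. If $\alpha^j=0$, take $\cE_j=0$. Otherwise omit the index $j$ from $A,B,q,\Gamma$, and note that $q=(A*\Gamma)/(B*\Gamma)$ by \eqref{semigroup}. Since $\int q\,(B*\Gamma)=\int A$, we have
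$$
\cH(A*\Gamma,B*\Gamma)-\cH(A,B)=\iint\Gamma(z-y)\Big[A(y)\log\frac{A(y)}{q(z)B(y)}-A(y)+q(z)B(y)\Big]\,dy\,dz .
$$
The inequality $X\log(X/Y)-X+Y\ge(\sqrt X-\sqrt Y)^2$ shows that this is at least $\int\cE_j$, where
$$
\cE_j(y)=\int\Gamma(z-y)\Big(\sqrt{A(y)}-\sqrt{q(z)B(y)}\Big)^2\,dz .
$$
The sequences of measures are nonincreasing, so $A*\Gamma\le A_{j-\kappa}$ and $B*\Gamma\le B_{j-\kappa}$. Therefore $\int\cE_j\le\cH_{j-\kappa}-\cH_j$. This also holds when $\alpha^j=0$. Summing in $j$ gives the last assertion of \eqref{twosided}.

The function $q$ is a quotient of $(j-\kappa)$-tempered functions. Hence $q(z)\approx q(y)$ on the set $\{z:\|z-y\|_{j-\kappa}\le1\}$, which carries a fixed proportion of the mass of $\Gamma(\cdot-y)$. Average the inequality $X\le2Y+2(\sqrt X-\sqrt Y)^2$ over this set, with $\{X,Y\}=\{A(y),q(z)B(y)\}$ taken in either order. This gives the first two assertions.
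\end{proof}

\subsection{Invariance of the energy at higher frequencies}
The next lemma is where $a>1$ is essential.

\begin{lemma}\label{transport}
Let $j\ge\kappa$, $j'\ge j+\ell$ and $\theta\in\Theta_{j'}$. If $|\sigma|\le2^nR2^{-j}$, then
$$
(\nu_\theta*\Pi_j)(y+\sigma v_\theta)\approx(\nu_\theta*\Pi_j)(y)\qquad(y\in\R^{n+1}).
$$
\end{lemma}

\begin{proof}
Write $N=2^j$ and $N'=2^{j'}$. By the choice of $\ell$, both $N'/N$ and $(N'/N)^{a-1}$ are at least $R$. Put $\tau=\sigma/|\nabla\phi(\xi_\theta)|$. Then
$$
|\tau|\lesssim RN^{-1}(N')^{1-a}\le N^{-a}.
$$
Let $\chi_\theta$ be a bump function equal to $1$ on $\theta$ and supported in $2\theta$. We have
$$
u_\theta(x+\sigma v_\theta,t+\tau)=m(D)[u_\theta(\cdot,t)](x),\qquad m(\xi)=\chi_\theta(\xi)e^{i(\sigma v_\theta\cdot\xi+\tau\phi(\xi))}.
$$
On $2\theta$ the gradient of the phase is $O(|\sigma|/R)=O(N^{-1})$. Its derivatives of order $k\ge2$ are $O(RN^{-1}(N')^{1-k})=O(N^{-k})$. Also $|\partial^\gamma\chi_\theta|\lesssim(R/N')^{|\gamma|}\le N^{-|\gamma|}$. Thus $|\partial^\gamma m|\lesssim N^{-|\gamma|}$ for every $\gamma$.

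The weight $\Psi(z)=\Pi_j(y-z)w(z)$ is $j$-tempered. Applying Lemma~\ref{weights}(ii) for each $t$ gives
$$
\int\Psi(z)\,|u_\theta(z+(\sigma v_\theta,\tau))|^2\,dz\lesssim\int\Psi|u_\theta|^2 .
$$
Change variables on the left. The shift by $(\sigma v_\theta,\tau)$ changes $w$ by a bounded factor, since $|\sigma|+|\tau|\lesssim1$. The shift by $(0,\tau)$ changes $\Pi_j$ by a bounded factor, since $|\tau|\lesssim N^{-a}$. This proves $\lesssim$. The reverse inequality follows on replacing $(y,\sigma)$ by $(y+\sigma v_\theta,-\sigma)$.
\end{proof}

\subsection{Waves tangent to a subspace}
Let $\Lambda\subset\R^n$ be a linear subspace. Call a cube $\theta$ \emph{tangent} to $\Lambda$ if $\dist(v_\theta,\Lambda)<1/K$. Let $u_j^\Lambda$ be the sum of the $u_\theta$ over the tangent cubes $\theta\in\Theta_j$.

\begin{lemma}\label{tangent}
Let $\dim\Lambda\ge1$ and $j\ge\kappa$. Let $M\ge0$ satisfy $\int M(x,t)\,dt\le1$ for every $x$, and let $\overline M(y)$ be the average of $M(y+h)$ over $\{h\in\Lambda:|h|\le K2^{-j}\}$. Let $Y$ be a measurable set such that each $y\in Y$ satisfies $\|y-z\|_j\le1$ for some $z\in\Omega\times[0,1]$ with $|u_j^\Lambda(z)|\ge1/2$. Then, for every bounded $(j-\kappa)$-tempered function $q$,
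$$
\int_Yq\,\overline M\lesssim K^{-1/2}\int q\,d\nu_j .
$$
\end{lemma}

\begin{proof}
Put $\Psi=qw$, which is $(j-\kappa)$-tempered. On $Y$ we have $w\approx1$. By Lemma~\ref{weights}(iii), applied for each $t$, it suffices to prove
\begin{equation}\label{tangoal}
\int_Y\Psi\,\overline M\lesssim K^{-1/2}\,2^{aj}\int\Psi|u_j^\Lambda|^2 .
\end{equation}
Pass to the variables $(2^jx,2^{aj}t)$ and divide $M$ by $2^{aj}$. This preserves $\int M\,dt\le1$ and removes the factor $2^{aj}$ from \eqref{tangoal}. The function $u_j^\Lambda$ becomes a solution $U$ for the symbol $\phi_j(\xi)=2^{-aj}\phi(2^j\xi)$, whose derivatives are bounded on $\{1/2\le|\xi|\le3\}$ uniformly in $j$. The average defining $\overline M$ is now over $|h|\le K$, and $\Psi(y+z)\lesssim(1+|z|/K)^C\Psi(y)$.

Write $x=(x',x'')\in\Lambda\times\Lambda^\perp$, and similarly $\xi=(\xi',\xi'')$. Tangency implies that the spectrum of $U$ lies in
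$$
\{(\xi,\phi_j(\xi)):1\le|\xi|\le2,\ |\nabla_{\xi''}\phi_j(\xi)|\lesssim1/K\}.
$$
Tile $\R^{n+1}$ by cubes $Q$ of side $K$ adapted to these coordinates. Let $\psi_Q$ be translates of a Schwartz function at scale $K$, with spectrum in the ball of radius $1/K$ and with $|\psi_Q|\ge1$ on $2Q$. Put $G=\psi_QU$.

If $(\xi,\tau)$ belongs to the spectrum of $G$, then $|\nabla_{\xi''}\phi_j(\xi)|\lesssim1/K$ and $|\tau-\phi_j(\xi)|\lesssim1/K$. Fix $\xi'$ and apply Lemma~\ref{sard} to $\xi''\mapsto\phi_j(\xi',\xi'')$, after cutting $\phi_j$ off smoothly outside a neighborhood of $\{1\le|\xi|\le2\}$. It follows that the possible values of $\tau$ form a set of measure $O(K^{-1/2})$. Plancherel's theorem in $x'$, followed by Cauchy--Schwarz in $\tau$, gives
\begin{equation}\label{bern}
\sup_t\int_\Lambda|G(x',x'',t)|^2\,dx'\lesssim K^{-1/2}\iint|G(x',x'',t)|^2\,dx'\,dt .
\end{equation}

On $Q$ we have $\overline M\lesssim M_Q(x'',t)$, where $M_Q$ is the average of $M(\cdot,x'',t)$ over a ball of radius $CK$ in $\Lambda$ depending only on $Q$. The function $M_Q*W_0$ is independent of $x'$, and its integral in $t$ is $O(1)$. By Lemma~\ref{weights}(i), $|G|^2*W_0\gtrsim1$ on $Y\cap Q$. Using \eqref{bern}, we obtain
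$$
\int_{Y\cap Q}\overline M\lesssim\int(M_Q*W_0)|G|^2\lesssim\int_{\Lambda^\perp}\sup_t\int_\Lambda|G|^2\,dx'\,dx''\lesssim K^{-1/2}\int|\psi_QU|^2 .
$$
Multiply by the value of $\Psi$ at the center of $Q$ and sum over $Q$. This gives \eqref{tangoal}.
\end{proof}

\subsection{The proof of Proposition~\ref{key}}
By homogeneity it suffices to show that the set $E=\{x\in\Omega:b_J(x)>1\}$ satisfies
\begin{equation}\label{goal}
|E|\lesssim e^{-c\sqrt J}\|f\|_{H^s}^2 .
\end{equation}
Assume $|E|>0$. Since $S\ge1$ on $E$, Lemma~\ref{smooth} gives $|E|<\infty$ and $X:=\|f\|_{H^s}^2/|E|\gtrsim1$. Let $K$ be the least power of $2$ with $K\ge\max\{K_0,X^2\}$. We shall prove that
\begin{equation}\label{Jbound}
J\lesssim\kappa^2 .
\end{equation}
As $\kappa\approx\log(2+X)$ and $X\gtrsim1$, this implies \eqref{goal}.

\medskip\noindent\textbf{Step 1: the graph and the blocks.}
For $x\in E$, choose measurably a rational time $t(x)\in[0,1]$ such that $|u_j(z(x))|\ge1$ for at least $J$ indices $j$, where $z(x)=(x,t(x))$. For $F\subset E$, let $\mu_F$ be the image under $z$ of Lebesgue measure on $F$. Put $\mu=\mu_E$.

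Let $J_1=C_1\kappa^2$, where $C_1$ is a large integer on which no implicit constant below depends. Suppose, for a contradiction, that $J\ge(n+2)(J_1+\ell+\kappa)$. From the indices attached to $x$ we can then select measurably $n+1$ blocks $\cJ_1(x),\dots,\cJ_{n+1}(x)$, each consisting of $J_1$ indices $j\ge\kappa$, such that
\begin{equation}\label{gap}
\min\cJ_i(x)\ge\max\cJ_{i+1}(x)+\ell\qquad(1\le i\le n).
\end{equation}
Define
$$
\Sigma(z)=\sum_{j\ge\kappa}\int\frac{\Pi_{j-\kappa}(y-z)}{(\mu*\Pi_{j-\kappa})(y)}\,d\nu_j(y).
$$
By \eqref{mass}, $\int\Sigma\,d\mu=\sum_j\|\nu_j\|\lesssim K^{1/2}|E|$. Hence there is $F_0\subset E$ with $|F_0|\ge|E|/2$ and
\begin{equation}\label{Sigma}
\Sigma(z(x))\lesssim K^{1/2}\qquad(x\in F_0).
\end{equation}

\medskip\noindent\textbf{Step 2: the induction.}
Put $\delta=\frac12(6R)^{-n}$. We construct sets $F_0\supset F_1\supset\dots\supset F_{n+1}$ and vectors $v_1,\dots,v_{n+1}\in\mathcal N$ with the following properties for $1\le i\le n+1$:
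\begin{enumerate}
\item[(a)] $|F_i|\ge\frac12R^{-in}|E|$;
\item[(b)] $\dist(v_i,\operatorname{span}\{v_1,\dots,v_{i-1}\})\ge1/K$;
\item[(c)] for every $x\in F_i$ there are $j'\in\cJ_i(x)$ and $\theta\in\Theta_{j'}$ with $v_\theta=v_i$ and $|u_\theta(z(x))|\ge\delta$.
\end{enumerate}
Property (b) is impossible for $n+1$ vectors in $\R^n$, so this construction will give the contradiction.

Suppose that the construction has been carried out up to some $k$ with $0\le k\le n$. Let $\Lambda=\operatorname{span}\{v_1,\dots,v_k\}$. Let $F$ be the set of $x\in F_k$ such that $|u_\theta(z(x))|<\delta$ for every $j\in\cJ_{k+1}(x)$ and every $\theta\in\Theta_j$ not tangent to $\Lambda$. By the choice of $\delta$,
\begin{equation}\label{tanlarge}
|u_j^\Lambda(z(x))|\ge1/2\qquad(x\in F,\ j\in\cJ_{k+1}(x)).
\end{equation}
If $|F|\le|F_k|/2$, we obtain $F_{k+1}\subset F_k\setminus F$ and $v_{k+1}$ by pigeonholing over the at most $R^n/2$ directions in $\mathcal N$. When $k=0$ no cube is tangent, so $F$ is empty. It remains to rule out the case
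\begin{equation}\label{bad}
k\ge1,\qquad|F|>|F_k|/2\ge\tfrac14R^{-n^2}|E| .
\end{equation}

\medskip\noindent\textbf{Step 3: invariance along $\Lambda$.}
Assume \eqref{bad}. For $j\ge0$ let $F^j=\{x\in F:\max\cJ_{k+1}(x)\ge j\}$, and put
$$
\alpha^j=\mu_{F^j},\qquad\beta_0^j=\mu,\qquad\beta_i^j=C_2\delta^{-2}\sum_{j'\ge j+\ell}\ \sum_{\theta\in\Theta_{j'},\ v_\theta=v_i}\nu_\theta\quad(1\le i\le k).
$$
These sequences are nonincreasing in $j$. Write $A_j=\alpha^j*\Pi_j$ and $B_{i,j}=\beta_i^j*\Pi_j$.

We claim that $A_j\le B_{i,j}$ for $0\le i\le k$ if the constant $C_2$ is large enough. This is clear for $i=0$. Let $i\ge1$, fix $y$, and put $\Psi(z)=\Pi_j(y-z)w(z)$. For $x\in F^j$, the index $j'$ in (c) is at least $j+\ell$, by \eqref{gap}. Thus
$$
\Pi_j(y-z(x))\le4\delta^{-2}\sum_{j'\ge j+\ell}\ \sum_{\theta\in\Theta_{j'},\ v_\theta=v_i}(\Psi|u_\theta|^2)(z(x)).
$$
The weight $\Psi$ is $j'$-tempered for each $j'$ in this sum. Integrating over $F^j$ and applying Lemma~\ref{weights}(i) proves the claim.

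By \eqref{mass} and \eqref{bad}, $\|\beta_i^0\|\le R^C|F|$ for a constant $C$. Apply Lemma~\ref{entropy} to each pair $(\alpha^j,\beta_i^j)$ with $\mathfrak a=|F|$ and $\mathfrak b=R^C|F|$. Denote the resulting ratios by $q_{i,j}$, and let $\cE_j$ be the sum of the $k+1$ error functions. Then
\begin{equation}\label{err}
\sum_{j\ge\kappa}\int\cE_j\lesssim\kappa^2|F| .
\end{equation}

Let $j\ge\kappa$, $1\le i\le k$ and $|\sigma|\le2^nR2^{-j}$. Translation by $\sigma v_i$ changes $B_{i,j}$ by a bounded factor, by Lemma~\ref{transport}. It also changes $q_{i,j}$ by a bounded factor, since $q_{i,j}$ is $(j-\kappa)$-tempered. The two pointwise inequalities in \eqref{twosided} therefore give
\begin{equation}\label{onestep}
A_j(y)\lesssim A_j(y+\sigma v_i)+\cE_j(y)+\cE_j(y+\sigma v_i).
\end{equation}

Now let $h\in\Lambda$ with $|h|\le K2^{-j}$, and write $h=\sum_{i\le k}\sigma_iv_i$. Solving successively for $\sigma_k,\dots,\sigma_1$ and using (b), we find
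$$
|\sigma_i|\le(2K)^k|h|\le2^nR2^{-j}.
$$
Put $h_l=\sum_{i\le l}\sigma_iv_i$ for $0\le l\le k$. Apply \eqref{onestep} $k$ times, and then the first inequality of \eqref{twosided} with $i=0$. Since $q_{0,j}(y+h)\approx q_{0,j}(y)$, we get
$$
A_j(y)\lesssim q_{0,j}(y)\,M_j(y+h)+\sum_{l=0}^k\cE_j(y+h_l),\qquad M_j:=\mu*\Pi_j .
$$
Averaging over $h$ yields
\begin{equation}\label{plate}
A_j\lesssim q_{0,j}\,\overline{M_j}+\widetilde\cE_j,\qquad\int\widetilde\cE_j=(k+1)\int\cE_j,
\end{equation}
where $\overline{M_j}$ is the average defined in Lemma~\ref{tangent}.

\medskip\noindent\textbf{Step 4: counting the large frequencies.}
For $j\ge\kappa$ let $E_j=\{x\in F:j\in\cJ_{k+1}(x)\}$, which is contained in $F^j$. Put
$$
Y_j=\bigcup_{x\in E_j}\{y:\|y-z(x)\|_j<1\}.
$$
The set $\{\|z\|_j<1\}$ carries a fixed proportion of the mass of $\Pi_j$, so $|E_j|\lesssim\int_{Y_j}A_j$.

Because $\mu$ lies on a graph, $\int M_j(x,t)\,dt$ is a Poisson average of $1_E$ and is at most $1$. Also $q_{0,j}\le1$. In view of \eqref{tanlarge}, Lemma~\ref{tangent} applies, and \eqref{plate} gives
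\begin{equation}\label{Ej}
|E_j|\lesssim K^{-1/2}\int q_{0,j}\,d\nu_j+\int\cE_j .
\end{equation}
Since $q_{0,j}\le(\mu_F*\Pi_{j-\kappa})/(\mu*\Pi_{j-\kappa})$ and $F\subset F_0$, it follows from \eqref{Sigma} that
$$
\sum_{j\ge\kappa}\int q_{0,j}\,d\nu_j\le\int_F\Sigma(z(x))\,dx\lesssim K^{1/2}|F| .
$$
Summing \eqref{Ej} and using \eqref{err}, we conclude that
$$
C_1\kappa^2|F|=J_1|F|=\sum_{j\ge\kappa}|E_j|\lesssim\kappa^2|F| .
$$
This is false if $C_1$ is large enough. Hence \eqref{bad} cannot occur, the construction in Step 2 continues up to $n+1$, and we have the desired contradiction. Thus $J<(n+2)(J_1+\ell+\kappa)$, which is \eqref{Jbound}. \qed

\section{The proof of the sufficiency part in Theorem~\ref{main}}\label{suff}

Assume first that $\widehat f$ has compact support. For $l\ge0$ put $T_l=\sum_{J>l}b_J$. By Proposition~\ref{key}, after decreasing $c$,
\begin{equation}\label{tail}
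\|T_l\|_{L^{2,\infty}(\Omega)}\lesssim e^{-c\sqrt l}\|f\|_{H^s}.
\end{equation}
The case $l=0$ gives the maximal estimate in the stronger form
\begin{equation}\label{absolute}
\Big\|\sup_{0\le t\le1}\sum_j|u_j|\Big\|_{L^{2,\infty}(\Omega)}\lesssim\|f\|_{H^s}.
\end{equation}

For the variation, fix $x$ and times $0\le t_0<\dots<t_L\le1$. Put
$$
d_i=\Big(\sum_j|u_j(x,t_i)-u_j(x,t_{i-1})|^2\Big)^{1/2},
$$
so that $\sum_id_i^2\le S(x)^2$. Given $l\ge1$, set aside the $l$ indices $j$ for which $|u_j(x,t_i)|$ is largest, and likewise at time $t_{i-1}$. Apply Cauchy--Schwarz to these at most $2l$ indices. The others contribute at most $T_l(x)$ at each of the two times. Hence
$$
|u(x,t_i)-u(x,t_{i-1})|\le\sqrt{2l}\,d_i+2T_l(x).
$$
The $m$-th largest $d_i$ is at most $m^{-1/2}S(x)$. For the corresponding increment choose $l=l_m=\lceil m^\eta\rceil$, where $\eta=\frac12-\frac1r>0$. We obtain
$$
V^r_{[0,1]}\{u\}(x)\le2S(x)\Big(\sum_{m\ge1}m^{-r(1-\eta)/2}\Big)^{1/r}+2\sum_{m\ge1}T_{l_m}(x).
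$$
The first series converges because $r(1-\eta)/2=r/4+1/2>1$. Lemma~\ref{smooth} and \eqref{tail} now give \eqref{local} and \eqref{global} for such $f$.

Now let $f\in H^{1/2}(\R^n)$ be arbitrary. Apply \eqref{absolute} to $\sum_{l\le j\le l'}f_j$ and let $l'\to\infty$. By monotone convergence,
$$
\Big\|\sup_{0\le t\le1}\sum_{j\ge l}|u_j|\Big\|_{L^{2,\infty}(B^n(0,1))}\lesssim\Big\|\sum_{j\ge l}f_j\Big\|_{H^{1/2}}\longrightarrow0\qquad(l\to\infty).
$$
The functions on the left decrease with $l$, so they tend to $0$ almost everywhere in the ball. By translation invariance they do so almost everywhere in $\R^n$.

Thus, for almost every $x$, the series $\sum_ju_j(x,\cdot)$ converges absolutely and uniformly on $[0,1]$ to a continuous function $u(x,\cdot)$. For each fixed $t$ the series also converges in $L^2$ to $e^{it\phi(D)}f$. Hence $u$ represents the solution, and $u(x,0)=f(x)$ almost everywhere. This proves \eqref{ae}. The last assertion of Theorem~\ref{conv} follows from this and Theorem~\ref{thA}.

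Finally, the supremum and the variation are lower semicontinuous under pointwise convergence in $t$. Passing to the limit in the partial sums extends \eqref{local} to all $f\in H^{1/2}$ and \eqref{global} to all $f\in H^{a/2}$. \qed

\section{The proof of the necessity part in Theorem~\ref{main}}\label{counter}

In this section $N$ is large and $c>0$ is a small constant. We take $\rho=1$ when testing \eqref{local} and $\rho=N^{1-a}$ when testing \eqref{global}. The letter $s$ now denotes an arbitrary Sobolev exponent on the right-hand side.

\subsection{Counterexample in the range $r<2$}
We sample at times where the leading oscillation alternates in sign, as in \cite[Section 5]{CT1}. By \eqref{symbol}, $\phi$ varies by $\gtrsim N^a$ on a suitable segment of length $cN$ in $\{|\xi|\approx N\}$. So there is $\xi_0$ with $|\xi_0|\approx N$ and $|\phi(\xi_0)|\approx N^a$. Let $\widehat f=1_{B^n(\xi_0,\rho)}$. Then
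$$
u(x,t)=e^{i(x\cdot\xi_0+t\phi(\xi_0))}G(x,t),\qquad\operatorname{Re}G(x,t)\gtrsim\rho^n
$$
for $|x|\le c/\rho$ and $0\le t\le cN^{1-a}/\rho$. This time interval lies in $[0,1]$ and contains $\gtrsim N/\rho$ of the points $l\pi/|\phi(\xi_0)|$, $l\in\mathbb Z$. Consecutive points give increments of size $\gtrsim\rho^n$. Therefore
$$
\|V^r_{[0,1]}\{u\}\|_{L^{2,\infty}(\Omega)}\gtrsim\rho^{n/2}(N/\rho)^{1/r},\qquad\|f\|_{H^s}\approx\rho^{n/2}N^s .
$$
The local estimate requires $s\ge1/r$ and the global estimate requires $s\ge a/r$. Hence \eqref{local} and \eqref{global} fail for $r<2$.

\subsection{Counterexample for the nonelliptic equation}
We use a variant of the example in \cite{RVV}. After a linear change of variables, \eqref{nonell} becomes $\xi_1\xi_2+Q(\xi'')$, where $Q$ is a quadratic form in $\xi''\in\R^{n-2}$. Let $\widehat f=1_\Xi$, where
$$
\Xi=[0,N]\times[N,N+\rho]\times B^{n-2}(0,\sigma),\qquad1\le\sigma\le(N\rho)^{1/2}.
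$$
Consider the points with $-c/\rho<x_1<0$, $|x_2|<c/\rho$ and $|x''|<c/\sigma$, and choose $t=-x_1/N\in[0,1]$. For $\xi\in\Xi$ the phase equals
$$
Nx_2+(x_2+t\xi_1)(\xi_2-N)+x''\cdot\xi''+tQ(\xi'')=Nx_2+O(c).
$$
Thus $\sup_t|u|\gtrsim|\Xi|$ on a subset of $\Omega$ of measure $\approx\rho^{-2}\sigma^{2-n}$. Since $|\Xi|\approx N\rho\sigma^{n-2}$ and $\|f\|_{H^s}\approx N^s|\Xi|^{1/2}$, we have
$$
\frac{\|\sup_{0\le t\le1}|u|\|_{L^{p,\infty}(\Omega)}}{\|f\|_{H^s}}\gtrsim N^{1/2-s}\rho^{1/2-2/p}\sigma^{(n-2)(1/2-1/p)}.
$$
For $p=2$ and $\sigma=1$, this forces $s\ge1/2$ in the local estimate. It forces $s\ge1$ in the global estimate, where $\rho=N^{-1}$. The same conclusions hold for the variation alone, because $\sup_t|u|\le|f|+V^r_{[0,1]}\{u\}$ and $\|f\|_2$ is of lower order.

Finally, take $\rho=1$, $\sigma=N^{1/2}$ and $s=1/2$. The ratio is then unbounded whenever $n\ge3$ and $p>2$. This completes the proof of Theorem~\ref{main}. \qed

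\end{document}
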